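\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}

\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\Aa}{\mathbb A}
\newcommand{\Bb}{\mathbb B}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Fl}{\mathscr F}
\newcommand{\GK}{\mathscr G_K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bH}{\mathbf H}
\newcommand{\bD}{\mathbf D}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\pet}{\textup{pro\'et}}
\newcommand{\et}{\textup{\'et}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\LC}{LC}
\DeclareMathOperator{\Sp}{Sp}

\numberwithin{equation}{section}
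\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{examples}[theorem]{Examples}

\title{On the $p$-adic pro-\'etale cohomology of period domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the geometric $p$-adic pro-\'etale cohomology of the weakly admissible period domains of Rapoport--Zink, for every reductive group over a $p$-adic field, every isocrystal, every cocharacter and every $p$. Each cohomology group is a Fr\'echet space. It is an extension of the dual of an explicit smooth representation by the exact classes in Hodge cohomology. For Drinfeld spaces this is the theorem of Colmez--Dospinescu--Nizio\l{} that was reproved by Bosco. The main step is to determine the Hodge filtration of a period domain and to show that its Hodge--de Rham spectral sequence degenerates on the second page.
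\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $p$ is a prime number, $F$ is a finite extension of $\Qp$, and $C$ is the completion of an algebraic closure of $F$. The absolute Galois group of a finite extension $K$ of $F$ is written $\GK$.

\subsection{History and motivation}
For the Drinfeld space $\mathbb H^d$ over $F$, Colmez--Dospinescu--Nizio\l{} \cite{CDN} established a strictly exact sequence of Fr\'echet spaces
\begin{equation}\label{drinfeld}
0\to \Omega^{n-1}(\mathbb H^d_C)/\ker d\to H^n_{\pet}(\mathbb H^d_C,\Qp(n))\to \Sp_n(\Qp)^*\to 0 .
\end{equation}
Here $\Sp_n$ is the generalized Steinberg representation found by Schneider--Stuhler \cite{SS} in $\ell$-adic and de Rham cohomology. Orlik \cite{Or3} gave another proof, without the topologies. Bosco \cite[Theorem 1.1]{Bos} gave a third, using period sheaves and condensed mathematics.

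The space $\mathbb H^d$ is the first example of a period domain in the sense of \cite{RZ,DOR}. For quasi-split groups and basic isocrystals, the compactly supported \'etale cohomology of period domains was computed by Orlik \cite{Or1} for $\ell\ne p$, and by Colmez--Dospinescu--Hauseux--Nizio\l{} \cite{CDHN} for $\ell=p$ odd. In the same setting, with $p\ge5$, Pignon-Ywanne \cite{PY} obtained the \'etale cohomology with $\mathbb F_p$-coefficients. Spenke \cite{Spe} studied the cohomology of certain line bundles on some period domains.

We know of no published extension of \eqref{drinfeld} to general period domains, even for $\mathrm{GL}_n$ and the trivial isocrystal. The \'etale groups just mentioned do not contain the differential forms of \eqref{drinfeld}. The comparison theorems of \cite{CN,Bos2} place pro-\'etale cohomology in a long exact sequence, but to use it one must understand the cohomology of the truncated de Rham complexes. On a Stein space this is read off from global forms. Period domains are rarely Stein.

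\subsection{Main result}
Let $G$ be a connected reductive group over $F$, let $\{\mu\}$ be a conjugacy class of geometric cocharacters, and let $b\in G(\breve F)$. Write $\nu$ for the Newton cocharacter of $b$ and $J$ for its $\sigma$-centralizer. We take $b$ to be $s$-decent for some $s$, which does not restrict its class. Let $K$ be a finite extension of $F$ containing the reflex field and the unramified extension of degree $s$. Let $\Fl$ be the flag variety of $\{\mu\}$ over $K$, and let $X\subset\Fl^{\ad}$ be the weakly admissible locus, assumed non-empty.

Let $\cW$ be the finite $\GK$-set indexing the Schubert cells of $\Fl$, and let $c(w)$ be the codimension of the cell $w$. In Definition \ref{defT} we attach to $w$ a subcomplex $\cT_w$ of a subdivided spherical building of $J$, cut out by one explicit inequality. Its reduced cohomology groups $\widetilde H^k(\cT_w)$ are smooth $\Qp$-representations of $J(F)$ of finite length, with Jordan--H\"older factors given by Proposition \ref{steinberg}. Let $\Delta$ be the set of relative simple roots of $J$, and let $v_I$ be the generalized Steinberg representation attached to $I\subset\Delta$. A star denotes the dual, with the weak topology.

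\begin{theorem}\label{main}
For all $n\ge0$ there is a strictly exact sequence of $J(F)\times\GK$-Fr\'echet spaces
\[
0\to\bigoplus_{j\ge1}\bigl(H^{n-j}(X,\Omega^{j-1})/\ker d\bigr)\hot_K C(-j)\to H^n_{\pet}(X_C,\Qp)\to V^n\to0
\]
with the following properties.
\begin{enumerate}[(i)]
\item $V^n$ has a finite equivariant filtration, which splits $J(F)$-equivariantly, with graded pieces
\[
\bigoplus_{w\in\cW,\ c(w)=j}\widetilde H^{2j-n-1}(\cT_w)^*(-j),\qquad j\ge0 .
\]
\item Suppose that $b$ is basic. Put $I_w=\{\alpha\in\Delta:(w\mu,\omega_\alpha)\le0\}$, where the $\omega_\alpha$ are the fundamental coweights of $J$, viewed as dominant coweights of $G$. Then, equivariantly for $J(F)\times\GK$,
\[
V^n\cong\bigoplus_{w\in\cW,\ 2c(w)-|\Delta\setminus I_w|=n}v_{I_w}^*(-c(w)).
\]
\item There is an isomorphism $V^n\hot_{\Qp}C\cong\bigoplus_j\gr^jH^n_{\dR}(X)\hot_KC(-j)$, and the extension above is the pullback to $V^n$ of the surjection
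\[
\bigoplus_jH^{n-j}(X,\Omega^j)^{d=0}\hot_KC(-j)\longrightarrow\bigoplus_j\gr^jH^n_{\dR}(X)\hot_KC(-j).
\]
\end{enumerate}
In (i) and (ii), $\GK$ acts through the Tate twists and by permuting the indices $w$.
\end{theorem}

The group need not be quasi-split, $b$ need not be basic, $\mu$ need not be minuscule, and $p$ is arbitrary. The statement presupposes the following result, which we prove first.

\begin{theorem}\label{hodge}
The groups $H^q(X,\Omega^j)$ are Fr\'echet spaces, and the maps $d$ between them have closed image. The Hodge--de Rham spectral sequence of $X$ degenerates at $E_2$.
\end{theorem}

\begin{examples}
(1) Take $G=\mathrm{PGL}_{d+1}$, $b=1$ and $\mu=(1,0,\dots,0)$, so that $X=\mathbb H^d$. The cell of codimension $n$ has $I_w=\{1,\dots,d-n\}$, so $V^n=\Sp_n(\Qp)^*(-n)$. As $X$ is Stein, only $j=n$ contributes on the left. This is \eqref{drinfeld}, and (iii) is the diagram of \cite[Theorem 8.1]{Bos}.

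(2) Take $G=\mathrm{PGL}_4$, $b=1$ and $\mu=(1,1,0,0)$. Then $X$ is the fourfold of lines in $\Pp^3$ which pass through no rational point and lie in no rational plane. The spaces $V^0,\dots,V^5$ are
\[
\Qp,\quad 0,\quad \Qp(-1),\quad (v_{\{1,2\}}\oplus v_{\{2,3\}})^*(-2),\quad v_{\{2\}}^*(-3),\quad v_\emptyset^*(-4).
\]
\end{examples}

\begin{rem}
The theorem covers the admissible locus only when it equals $X$; see \cite{CFS,Che} for when this happens. For non-basic $b$ we do not decide whether the filtration in (i) splits Galois-equivariantly.
\end{rem}

\subsection{Overview of the strategy}
Following Le Bras \cite{LB} and Bosco, we recover $\Qp$ from the period sheaves $\Bb_e$, $\Bb_{\dR}^+$ and $\Bb_{\dR}$. A version of Orlik's fundamental complex \cite{Or1} reduces the cohomology of $X$ to local cohomology along tubes around unions of Schubert varieties. For $\Bb_e$ and $\Bb_{\dR}$, homotopy invariance computes these local groups.

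The difficulty lies in $\Bb_{\dR}^+$, that is, in the complexes $\Omega^{\ge j}$. Here we use $\fg=\operatorname{Lie}G_K$, which acts on $X$ by vector fields however small $J$ is. Cartan's formula shows that $\fg$ kills the image of $H^n(\Omega^{\ge j})$ in $H^n(\Omega^{\ge j-1})$. On the other hand, we show that the kernel of $H^n(\Omega^{\ge j})\to H^n_{\dR}$ is built from completions of \emph{non-trivial} simple highest weight modules. So this kernel dies in $H^n(\Omega^{\ge j-1})$, which gives the degeneration. The same opposition between trivial and non-trivial modules determines the Hodge filtration. Its position is what makes $V^n$ a product of copies of $\Qp$, rather than of larger Banach--Colmez spaces.

The use of $\fg$-modules to study local cohomology along Schubert cells is due to Kempf \cite{Kem}, and was brought to $\mathbb H^d$ by Orlik \cite{Or2}.

\subsection{Leitfaden of the paper}
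Section \ref{sfund} constructs the fundamental complex. Section \ref{scoh} compares algebraic and analytic local cohomology, and \S\ref{shodge} proves Theorem \ref{hodge}. The period sheaves are treated in \S\ref{sdr} and \S\ref{se}, and Theorem \ref{main} is proved in \S\ref{sproof}. Appendix \ref{app}, which is independent of the other sections, contains the functional analysis.

\subsection{Notation and conventions}
Cohomology groups of analytic spaces are solid vector spaces, as in \cite{Bos}, and their tensor products are solid. We write $t\in B_{\dR}^+$ for Fontaine's period. For a rigid space $U$ over $K$, a pro-\'etale sheaf on $U_C$ is identified with its derived direct image on $|U|$, a complex of sheaves of solid vector spaces. We use the following results of \cite{Bos}.

\begin{enumerate}[(B1)]
\item The sequence $0\to\Qp\to\Bb_e\oplus\Bb_{\dR}^+\to\Bb_{\dR}\to0$ of pro-\'etale sheaves is exact (Corollary 4.18). On a point, this gives the same sequence for the condensed rings $B_e,B_{\dR}^+,B_{\dR}$.
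\item On a smooth $U$ there is a natural, $\GK$-equivariant, filtered quasi-isomorphism $\Bb_{\dR}\simeq\Omega_U^\bullet\otimes_KB_{\dR}$ (Corollary 6.12, Lemma 6.13, Theorem 6.5).
\item Let $\star\in\{e,\dR\}$. The geometric $\Bb_\star$-cohomology of a smooth affinoid is unchanged by taking the product with an open disc. Moreover $H^*_{\pet}(\Pp^c_C,\Bb_\star)=H^*_{\et}(\Pp^c_C,\Qp)\otimes B_\star$ (Propositions 6.18 and 7.20).
\item Fr\'echet spaces embed fully faithfully and exactly in solid vector spaces, and their closed subobjects are their closed subspaces. They are flat, and on them $\otimes=\hot$. For a sequence of $K$-Banach spaces, $R\varprojlim$ commutes with $-\otimes_KC$; and $R^1\varprojlim=0$ if, in each term, the closures of the images of the later terms stabilize. (These are A.24, A.32, A.33, A.37, A.65, A.67 and A.68, largely due to Clausen--Scholze.)
\end{enumerate}

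A \emph{system} is an inverse system of solid vector spaces indexed by $\mathbb N$, regarded as a pro-object. Systems form an abelian category. A morphism becomes levelwise after reindexing its source, and then kernels and cokernels are computed levelwise. We write systems in boldface. \emph{Finite} systems, \emph{tame} systems and systems \emph{of type $\cN$} are defined in Appendix \ref{app}.

\section{The fundamental complex}\label{sfund}

This section expresses the cohomology of $X$ through local cohomology along tubes.

\subsection{Period domains}
The group $J_K$ is the centralizer of $\nu$ in $G_K$ \cite[Chapter 1]{RZ}. Let $J'$ be the identity component of the kernel of $J\to G/G_{\rm der}$. Fix a rational inner product on cocharacters of $G$, invariant under conjugation and under the Galois group. We take $\mu$ dominant, write $\lambda^+$ for the dominant conjugate of a cocharacter $\lambda$, and identify $\cW$ with the Weyl group modulo the stabilizer of $\mu$.

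Let $x$ be a geometric point of $\Fl$, and let $\lambda$ be an $F$-rational cocharacter of $J'$. Choose a Borel subgroup $B$ of $G_{\overline K}$ inside the parabolic subgroup attached to $\lambda$. If $x$ lies in the $B$-orbit indexed by $w$, put
\[
f_x(\lambda)=f_w(\lambda):=(w\mu,\lambda^+)-(\nu,\lambda).
\]
The first term has another description. Embed $\Fl$ as the orbit of the highest weight line in a representation whose highest weight is a positive multiple of $(\mu,-)$. Up to that multiple, $(w\mu,\lambda^+)$ is the least $\lambda$-weight occurring in a vector that represents $x$. So $f_x(\lambda)$ does not depend on $B$, the condition $f_x(\lambda)>0$ is Zariski closed in $x$, and $f_x$ is concave on the cocharacter space of each split torus of $J'$.

Totaro's theorem (\cite[Theorem 3]{Tot}, \cite[Theorem 9.7.3]{DOR}) says that $x\in X$ if and only if $f_x(\lambda)\le0$ for all $F$-rational cocharacters $\lambda$ of $J'$. We use no other property of $X$.

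\subsection{Tits buildings}
Let $S\subset J'$ be a maximal split torus, and let $\mathfrak a^+\subset\mathfrak a=X_*(S)_{\mathbb R}$ be the closed cone defined by $\Delta$. The weights of $S$ on $\fg$ cut $\mathfrak a$ into a fan of pointed rational cones. If the fan is not simplicial, replace it by its barycentric subdivision. Let $\Sigma$ be the simplicial complex formed by the cones in $\mathfrak a^+$, where $\{0\}$ is the empty simplex. We fix an order on its vertices.

For $\sigma\in\Sigma$, let $P_\sigma\subset J$ be the parabolic subgroup attached to the interior points of $\sigma$. The profinite set
\[
\cT=\coprod_{\sigma\in\Sigma}J(F)/P_\sigma(F)
\]
is the set of simplices of a triangulation of the spherical building of the reductive group $J'$ \cite{CLT}. Any two simplices lie in an apartment, and an intersection of apartments is a subcomplex whose cone is convex. Let $\cT_r$ be the set of simplices with $r$ vertices, so that $\cT_0$ is a point.

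\begin{df}\label{defT}
Let $\Sigma_w\subset\Sigma$ be the full subcomplex on the vertices where $f_w>0$, and put $\cT_w=J(F)\cdot\Sigma_w$. We write $\widetilde H^k(\cT_w)$ for the cohomology of the complex of locally constant cochains $\LC(\cT_{w,k+1},\Qp)$, $k\ge-1$.

For a point $x$, let $\cT_x\subset\cT$ be the full subcomplex on the vertices where $f_x>0$. For $\tau\in\cT$, put $Y_\tau=\{x\in\Fl:\tau\in\cT_x\}$.
\end{df}

Each $Y_\tau$ is a closed subvariety defined over $K$, and $Y_\emptyset=\Fl$. By the choice of the fan, all cocharacters in $\tau=g\sigma$ are dominant for one Borel subgroup $B_\tau$ of $G_{\overline K}$. Hence $f_x$ is linear on $\tau$, and
\begin{equation}\label{cells}
Y_\tau\text{ is the union of the $B_\tau$-orbits indexed by the $w$ such that }\tau\in\cT_w .
\end{equation}
In particular, $x\in X$ if and only if $\cT_x$ has no vertex. We shall see in \S\ref{stubes} that $\cT_x$ is closed in $\cT$.

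\begin{lemma}\label{acyclic}
For $x\in\Fl^{\ad}\setminus X$, the complex $\LC(\cT_{x,\bullet},\Zz)$ is exact.
\end{lemma}

\begin{proof}
Fix a vertex $v$ of $\cT_x$. For $\tau\in\cT_x$, let $H(\tau)$ be the intersection of all apartments containing $v$ and $\tau$, and put $\Phi(\tau)=H(\tau)\cap\cT_x$. The locus $f_x>0$ in $H(\tau)$ is the set of rays of a non-empty convex cone not containing $0$, so it is contractible. It deformation retracts onto $\Phi(\tau)$, because $f_x$ is linear on simplices. Thus $\Phi(\tau)$ is acyclic, contains $\tau$, increases with $\tau$, and has bounded size.

By induction on $r$ we choose, for $\tau\in\cT_{x,r}$, a chain $h(\tau)$ on $\Phi(\tau)$ such that $\partial h(\tau)=\tau-h(\partial\tau)$. Up to isomorphism, there are only finitely many cycles of bounded $\ell^1$-norm on complexes of bounded size. So we can choose all $h(\tau)$ of $\ell^1$-norm at most a constant $A$. Then every cycle of norm $\le N$ bounds a chain of norm $\le AN$.

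For a profinite set $\Pi$, the condensed group $\Zz[\Pi]$ is the union of the profinite sets of finite sums of $\ell^1$-norm $\le N$ \cite[Proposition 2.1]{Sc2}. The chains of norm $\le AN$ whose boundary has norm $\le N$ form a profinite set, which surjects onto the profinite set of cycles of norm $\le N$. Hence the bounded complex $\Zz[\cT_{x,\bullet}]$ of condensed groups is exact. Now apply $\operatorname{Hom}(-,\Zz)$, and use $\operatorname{Ext}^i(\Zz[\Pi],\Zz)=0$ for $i>0$ \cite[Theorem 3.2]{Sc1}.
\end{proof}

\subsection{Tubes}\label{stubes}
Let $R$ be the homogeneous coordinate ring of a $G_K$-equivariant projective embedding of $\Fl$. Let $R^\circ$ be the $\cO_K$-algebra generated by a basis $(x_a)$ of $R_1$. For $f\in R_n$ with $n>0$, let $\Fl_f$ be the affine open set $f\ne0$. Its analytification is exhausted by the affinoids
\[
\Fl_{f,m}=\{|f|\ge|p|^m\max\nolimits_a|x_a|^n\},\qquad m\ge0.
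\]
Let $Y\subset\Fl$ be Zariski closed. Let $U_m(Y)$ be the union of the $\Fl_{f,m}$ over all homogeneous $f\in R^\circ$ of positive degree vanishing on $Y$. Generators of the ideal spanned by these $f$ suffice, so $U_m(Y)$ is quasi-compact. The \emph{tubes} $N_m(Y)=\Fl^{\ad}\setminus U_m(Y)$ are closed, increase with $Y$, and decrease with $m$ to $Y^{\ad}$. Put $N_m(\tau)=N_m(Y_\tau)$.

Choose compact open subgroups $J_0\supset J_1\supset\cdots$ of $J(F)$, normal in $J_0$ and with trivial intersection, such that $J_m$ preserves $R^\circ$ and acts trivially on $R^\circ/p^{m+1}$. Then $N_m(g\tau)=gN_m(\tau)$ for $g\in J_0$, and $N_m(\tau)$ depends only on $J_m\tau$. In particular $\cT_x$ is the decreasing intersection of the open and closed sets $\{\tau:x\in N_m(\tau)\}$.

Define complexes of sheaves on $|\Fl^{\ad}|$ by
\[
\mathcal K_m^r=\bigoplus_{\tau\in J_m\backslash\cT_r}\Zz_{N_m(\tau)},\qquad r\ge0,
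\]
with the simplicial differential. Restriction gives maps $\mathcal K_m\to\mathcal K_{m+1}$.

The whole group $J(F)$ acts on the ind-object $(\mathcal K_m)$. Indeed, $J_0$ has finitely many orbits on $\cT$, so the ideals of the $Y_\tau$ in $R^\circ$ are generated in bounded degree. Hence, given $g\in J(F)$ and $m$, there is an $m'$ such that $gJ_{m'}g^{-1}\subset J_m$ and $gN_{m'}(\tau)\subset N_m(g\tau)$ for all $\tau$.

For a bounded below complex $\cE$ of sheaves of solid vector spaces on $|\Fl^{\ad}|$, define systems
\[
\bH^n(\cE)=\bigl(\underline{\operatorname{Ext}}^n(\mathcal K_m,\cE)\bigr)_m,\qquad
\bH^s_Y(\cE)=\bigl(H^s_{N_m(Y)}(\Fl^{\ad},\cE)\bigr)_m .
\]

\begin{prop}\label{fund}
There are natural exact sequences
\begin{equation}\label{milnor}
0\to R^1\varprojlim\bH^{n-1}(\cE)\to H^n(X,\cE)\to\varprojlim\bH^n(\cE)\to0
\end{equation}
and a natural spectral sequence of systems
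\begin{equation}\label{ss}
E_1^{-r,s}(\cE)=\Bigl(\bigoplus_{\tau\in J_m\backslash\cT_r}H^s_{N_m(\tau)}(\Fl^{\ad},\cE)\Bigr)_m\Longrightarrow\bH^{s-r}(\cE).
\end{equation}
They are $J(F)$-equivariant if $\cE$ is.
\end{prop}

\begin{proof}
The stalk of $\varinjlim\mathcal K_m$ at $x$ is $\LC(\cT_{x,\bullet},\Zz)$. By Lemma \ref{acyclic}, $\varinjlim\mathcal K_m$ therefore resolves the extension by zero of $\Zz_X$. So $R\Gamma(X,\cE)=R\varprojlim R\underline{\operatorname{Hom}}(\mathcal K_m,\cE)$, which gives \eqref{milnor}. The naive filtration of $\mathcal K_m$ gives \eqref{ss}.
\end{proof}

We write $W_\bullet$ for the resulting finite increasing filtration of $\bH^n(\cE)$, with $\gr^W_s=E_\infty^{n-s,s}$. The next lemma passes from a single tube to the sums in \eqref{ss}.

\begin{lemma}\label{transfer}
Suppose given systems $(H_m(\tau))_m$ for $\tau\in\cT_r$, whose truncation at level $m$ depends only on $J_m\tau$. Suppose that each $g\in J_0$ identifies the systems for $\tau$ and $g\tau$ levelwise, compatibly with $\operatorname{Ad}(g)$ if $\fg$ acts. If all these systems are zero, finite, or of type $\cN$, then the same holds for $(\bigoplus_{\tau\in J_m\backslash\cT_r}H_m(\tau))_m$.
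\end{lemma}

\begin{proof}
Each property says that sufficiently long transition maps factor through objects of a prescribed kind (Appendix \ref{app}). For type $\cN$, choose $m_0$ so that $J_{m_0}$ lies in the group $\mathcal G(\cO_K)$ of \S\ref{shw}; otherwise take $m_0=0$. We may treat the finitely many $J_{m_0}$-orbits separately. On one orbit, a factorization of $H_{m'}(\tau)\to H_m(\tau)$ for one $\tau$ gives one for every $\tau$, with the same $m'$. Take their direct sum over representatives modulo $J_{m'}$.
\end{proof}

\subsection{Generalized Steinberg representations}
For $I\subset\Delta$, let $P_I\subset J$ be the standard parabolic subgroup, with $P_\Delta=J$. Put $i_I=\LC(J(F)/P_I(F),\Qp)$ and $v_I=i_I/\sum_{I'\supsetneq I}i_{I'}$. The $v_I$ are irreducible and pairwise non-isomorphic. The constituents of $i_I$ are the $v_{I'}$ with $I'\supset I$, each occurring once \cite[X.4]{BW}.

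\begin{prop}\label{steinberg}
Let $C^\bullet_{w,I}$ be the complex of augmented $\Qp$-valued cochains on the finite complex $\Sigma_w$ that are supported on $\{\sigma:P_\sigma\subset P_I\}$. The constituents of $\widetilde H^k(\cT_w)$ are the $v_I$, with multiplicity $\dim H^k(C^\bullet_{w,I})$. If $b$ is basic, then $\widetilde H^k(\cT_w)$ is $v_{I_w}$ for $k=|\Delta\setminus I_w|-1$ and is zero otherwise.
\end{prop}

\begin{proof}
The terms of the cochain complex of $\cT_w$ are sums of subrepresentations of $i_\emptyset$, and the differentials are signed inclusions. A composition series of $i_\emptyset$ filters this complex, with graded pieces $v_I\otimes C^\bullet_{w,I}$. The associated spectral sequence degenerates because the $v_I$ are distinct.

If $b$ is basic, then $\nu$ is central and $\Sigma$ is the simplex with vertices $\omega_\alpha$. Its subcomplex $\Sigma_w$ is the face $\Delta\setminus I_w$. So $C^\bullet_{w,I}$ has a basis indexed by the sets $\sigma$ with $\Delta\setminus I\subset\sigma\subset\Delta\setminus I_w$. It is exact unless $I=I_w$, in which case it has a single basis element.
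\end{proof}

\section{Completed base change for coherent cohomology}\label{scoh}

Here we describe $\bH^s_Y(\Omega^{\ge j})$ as a system of $\fg$-modules, where $\fg$ acts by Lie derivatives.

\subsection{Comparison with algebraic cohomology}
Fix a Lie lattice $\fg^\circ\subset\fg$, and let $A_k$ be the completed enveloping algebras of \S\ref{shw}. The use of $b$-functions in the next proof is close to that of Bitoun--Bode \cite{BB}.

\begin{prop}\label{affine}
Let $f\in R^\circ$ be non-zero and homogeneous of positive degree, and put $M=\Gamma(\Fl_f,\Omega^i)$. Then $M$ is a finitely generated $U(\fg)$-module, and its identity map extends to an isomorphism of systems
\[
(A_k\otimes_{U(\fg)}M)_k\cong(\Gamma(\Fl_{f,m},\Omega^i))_m .
\]
\end{prop}

\begin{proof}
Passing to a Veronese subring, we may assume that $f\in R_1^\circ$. Choose a finitely generated graded $R^\circ$-submodule $\mathcal M$ that spans $\bigoplus_{n\ge0}H^0(\Fl,\Omega^i(n))$. Choose $e\ge0$ such that $\mathfrak l=p^e\fg^\circ$ preserves $R^\circ$ and $\mathcal M$; this can be checked on generators. Put $\Lambda_n=f^{-n}\mathcal M_n\subset M$, and let $U^c$ be the $\cO_K$-span of the products of at most $c$ elements of $\mathfrak l$. The Leibniz rule gives
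\begin{equation}\label{up}
\mathfrak l\Lambda_n\subset\Lambda_{n+1}.
\end{equation}

We need an estimate in the other direction. On $\Fl_{x_a}$, differential operators are generated by functions and $\fg$. By the existence of Bernstein's polynomial and the rationality of its roots \cite{Kas}, there is a non-zero $\beta\in\Zz[s]$, with rational roots, such that
\[
\beta(s)(f/x_a)^{s-1}\in\cO(\Fl_{x_a})[s]\cdot U(\fg)\bigl((f/x_a)^s\bigr)\qquad\text{for all }a .
\]
Expand by the Leibniz rule, multiply by $x_a^{s+N}$ with $N$ large, and multiply $\beta$ by a power of $p$. For some $c$ we obtain
\[
\beta(s)\,x_a^{N+1}f^{s-1}\in R_N^\circ[s]\cdot U^c(f^s).
\]
Put $s=-n$ and multiply by $\mathcal M_{n-N}$. The identity $v\,\xi(\phi)=\xi(v\phi)-\xi(v)\phi$, for $\xi\in\mathfrak l$, shows inductively that $\mathcal M_n\cdot U^c(f^{-n})\subset U^c\Lambda_n$. Also $\mathcal M_{n+1}=\sum_ax_a^{N+1}\mathcal M_{n-N}$ for large $n$. So there is an $n_0$ such that, for $n\ge n_0$,
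\[
\beta(-n)\Lambda_{n+1}\subset U^c\Lambda_n\qquad\text{and}\qquad\mathcal M_{n+1}=R_1^\circ\mathcal M_n .
\]
Up to a constant, $\beta(-n)$ is a product of factors $un+u'$ with $u,u'\in\Zz$ and $u>0$. Increasing $n_0$, we may assume that they are positive for $n\ge n_0$. The product of $un+u'$ over $n_0\le n<n_0+q$ divides $(u(n_0+q)+u')!$, whose valuation is $O(q)$. Hence there is an integer $c'$ such that
\begin{equation}\label{down}
p^{c'q}\Lambda_{n_0+q}\subset U^{cq}\Lambda_{n_0}\qquad\text{for all }q\ge0 .
\end{equation}
In particular $\Lambda_{n_0}$ generates $M$.

Consider the lattices $L_m=\sum_qp^{mq}\Lambda_{n_0+q}$ and $L'_k=U(p^k\fg^\circ)\Lambda_{n_0}$. As $L_m=\cO_K[p^mR_1^\circ/f]\,\Lambda_{n_0}$, the completion of $M$ for $L_m$ is $\Gamma(\Fl_{f,m},\Omega^i)$. Its completion for $L'_k$ is $A_k\otimes_{U(\fg)}M$. Finally, \eqref{up} gives $L'_{m+e}\subset L_m$, and \eqref{down} gives $L_{c'+ck}\subset L'_k$.
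\end{proof}

\begin{cor}\label{gaga}
Let $Y\subset\Fl$ be Zariski closed, and let $M_Y^{s,j}=H^s_Y(\Fl,\Omega^{\ge j})$ be the algebraic local hypercohomology. Then $M_Y^{s,j}$ is finitely generated over $U(\fg)$ and, compatibly with varying $j$,
\[
\bH^s_Y(\Omega^{\ge j})\cong(A_k\otimes_{U(\fg)}M_Y^{s,j})_k .
\]
\end{cor}

\begin{proof}
Cover $U_m(Y)$ by the $\Fl_{f,m}$, with $f$ in a finite set independent of $m$. Add the $\Fl_{x_a,m}$ to cover $\Fl^{\ad}$. By Tate's acyclicity theorem, in the form \cite[Lemma 5.6]{Bos}, local cohomology is computed by the kernel of the projection between the two \v Cech complexes of $\Omega^{\ge j}$.

We have $\Fl_{ff',m}\subset\Fl_{f,m}\cap\Fl_{f',m}\subset\Fl_{ff',2m}$. So Proposition \ref{affine} identifies this complex of systems with $(A_k\otimes_{U(\fg)}-)_k$ applied to its algebraic analogue; the differentials agree by density. We conclude because $U(\fg)$ is noetherian, $A_k$ is flat over it, and maps of finitely generated $A_k$-modules are strict.
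\end{proof}

\subsection{Schubert varieties}
For $\xi\in\fg$, contraction with $\xi$ maps $\Omega^{\ge j}$ into $\Omega^{\ge j-1}$. Cartan's formula $\xi=d\iota_\xi+\iota_\xi d$ thus shows:
\begin{equation}\label{cartan}
\text{the composite }\ \Omega^{\ge j}\xrightarrow{\ \xi\ }\Omega^{\ge j}\subset\Omega^{\ge j-1}\ \text{ is null-homotopic.}
\end{equation}
In particular $\fg$ acts trivially on all cohomology groups of $\Omega^\bullet$.

Assume now that $G_K$ is split, and choose $\fg^\circ$ as in \S\ref{shw}. Let $B$ be a Borel subgroup, and let $T\subset B$ be a split maximal torus as in \S\ref{shw}. Let $Y\subset\Fl$ be closed and $B$-stable, and let $O_w$ be a $B$-orbit that is open in $Y$, of codimension $c$. Let $\mathscr U$ be the translate of the big cell centred at the $T$-fixed point of $O_w$. Root subgroups give a $T$-equivariant isomorphism
\begin{equation}\label{chart}
\mathscr U\cong\Aa^l\times\Aa^c,\qquad\mathscr U\cap Y=O_w=\Aa^l\times\{0\}.
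\end{equation}
The weights of the coordinates $z_1,\dots,z_l$ are negative roots, and those of $y_1,\dots,y_c$ are positive roots.

\begin{prop}\label{local}
The system $\bH^s_Y(\Omega^\bullet)$ is finite, and it is zero for odd $s$. The map $\bH^s_Y(\Omega^{\ge j})\to\bH^s_Y(\Omega^\bullet)$ is zero for $s<2j$ and surjective for $s\ge2j$. Its kernel is of type $\cN$.
\end{prop}

\begin{proof}
Let $h\in\operatorname{Lie}T$ be the derivative of a regular dominant cocharacter. The algebraic local cohomology of $\Omega^i$ along $O_w\subset\mathscr U$ is concentrated in degree $c$. It has the basis
\[
z^\gamma y^{-\delta}\,dz_I\wedge dy_{I'},\qquad\gamma\in\Zz_{\ge0}^l,\quad\delta\in\Zz_{\ge1}^c,\quad|I|+|I'|=i .
\]
The eigenvalues of $h$ are $\le0$ and have finite multiplicity. The only basis vector of eigenvalue $0$ is $d\log y_1\wedge\dots\wedge d\log y_c$. The module is finitely generated, by Corollary \ref{gaga} and excision. So it lies in category $\cO$, and it has finite length. Removing the cells of $Y$ one at a time, we see that $M_Y^{s,j}$ has finite length, with simple highest weight constituents.

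Let $(-)_0$ be the generalized $0$-eigenspace of $h$, an exact functor. The basis shows that $R\Gamma_{O_w}(\mathscr U,\Omega^{\ge j})_0$ is zero for $j>c$. For $j\le c$ it is $K[-2c]$, independently of $j$. All these degrees are even, so the long exact sequences for removing cells break up. It follows that $(M_Y^{s,j})_0=0$ if $s$ is odd or $s<2j$, and that $(M_Y^{s,j})_0\to(M_Y^{s,0})_0$ is bijective if $s\ge2j$.

By \eqref{cartan}, $M_Y^{s,0}=(M_Y^{s,0})_0$ is a finite-dimensional trivial module. Hence $M_Y^{s,j}\to M_Y^{s,0}$ is zero for $s<2j$ and surjective otherwise. Its kernel is killed by $(-)_0$, so it has no trivial constituent. Now apply Corollary \ref{gaga}.
\end{proof}

\section{The Hodge--de Rham spectral sequence}\label{shodge}

We now carry Proposition \ref{local} through the spectral sequence \eqref{ss}. Put $\bH^n_{\dR}=\bH^n(\Omega^\bullet)$. Let $\bD^{n,j}$ and $\Fil^j$ be the kernel and the image of $\bH^n(\Omega^{\ge j})\to\bH^n_{\dR}$.

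\begin{prop}\label{key}\leavevmode
\begin{enumerate}[(i)]
\item The spectral sequence $E(\Omega^\bullet)$ consists of finite systems, its odd rows vanish, and it degenerates at $E_2$.
\item $\bH^n_{\dR}=\Fil^j\oplus W_{2j-1}$ for all $j$.
\item $\bD^{n,j}$ is tame, and it maps to zero in $\bH^n(\Omega^{\ge j-1})$.
\end{enumerate}
\end{prop}

\begin{proof}
All the assertions can be checked after a finite extension of $K$. So we assume that $G_K$ is split and that the $B_\tau$ are defined over $K$. Write $E_k(j)=E_k(\Omega^{\ge j})$, and let $E_k^{\ge2j}$ be the sum of the rows $s\ge2j$ of $E_k(0)$. By Proposition \ref{local} and Lemma \ref{transfer}, $E_1(0)$ is finite, its odd rows vanish, and the following holds for $k=1$:
\begin{itemize}
\item[$(*_k)$] for every $j$, the map $E_k(j)\to E_k(0)$ has image $E_k^{\ge2j}$, and its kernel $\mathbf N_k(j)$ is of type $\cN$.
\end{itemize}

Assume $(*_k)$. Then every $E_k^{\ge2j}$ is stable under $d_k$. If $k\ge2$, then $d_k$ strictly lowers the row, so $d_k=0$ on $E_k(0)$. For every $k\ge1$, the cohomology of $E_k^{\ge2j}$ is therefore $E_{k+1}^{\ge2j}$. Consider the exact sequence of complexes
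\[
0\to\mathbf N_k(j)\to E_k(j)\to E_k^{\ge2j}\to0 .
\]
The cohomology of $\mathbf N_k(j)$ is of type $\cN$, by Proposition \ref{typeN}(i), whereas $\fg$ acts trivially on $E_{k+1}^{\ge2j}$. By Proposition \ref{typeN}(ii), the connecting maps vanish. This proves $(*_{k+1})$, and with it (i).

At $E_\infty$ we find that $\bH^n(\Omega^{\ge j})\to\bH^n_{\dR}/W_{2j-1}$ is surjective on each graded piece, with kernel of type $\cN$. So the map is surjective, and its kernel $\bD$ is a finite successive extension of systems of type $\cN$. By Proposition \ref{typeN}, $\bD$ is tame and has no non-zero quotient on which $\fg$ acts trivially. Hence $\bD$ maps to zero in $\bH^n_{\dR}$. This gives $\bD=\bD^{n,j}$, and (ii). By \eqref{cartan}, $\fg$ acts trivially on the image of $\bD$ in $\bH^n(\Omega^{\ge j-1})$, so that image is zero too.
\end{proof}

Parts (i) and (ii) give a canonical decomposition into finite systems
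\begin{equation}\label{split}
\bH^n_{\dR}=\bigoplus_j\mathbf I^{n,j},\qquad\mathbf I^{n,j}=\Fil^j\cap W_{2j}\cong\Fil^j/\Fil^{j+1}\cong E_2^{n-2j,2j}(\Omega^\bullet).
\end{equation}

\begin{proof}[Proof of Theorem \ref{hodge}]
By Proposition \ref{key}(iii), the kernel of $\bH^n(\Omega^{\ge j+1})\to\bH^n(\Omega^{\ge j})$ is $\bD^{n,j+1}$, and its image meets $\bD^{n,j}$ trivially. Let $\mathbf Z^{n,j}$ be the cokernel. The long exact sequence of $0\to\Omega^{\ge j+1}\to\Omega^{\ge j}\to\Omega^j[-j]\to0$ yields exact sequences
\begin{gather}
0\to\bD^{n,j}\to\mathbf Z^{n,j}\to\mathbf I^{n,j}\to0,\label{closed}\\
0\to\mathbf Z^{n,j}\to\bH^{n-j}(\Omega^j)\to\bD^{n+1,j+1}\to0 .\notag
\end{gather}
The map $d$ is the composite $\bH^{n-j}(\Omega^j)\twoheadrightarrow\bD^{n+1,j+1}\hookrightarrow\bH^{n-j}(\Omega^{j+1})$. All the systems involved are tame. So \eqref{milnor} gives
\begin{equation}\label{limits}
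\begin{gathered}
\varprojlim\bD^{n,j}=H^{n-j}(X,\Omega^{j-1})/\ker d,\qquad\varprojlim\mathbf Z^{n,j}=H^{n-j}(X,\Omega^j)^{d=0},\\
\varprojlim\mathbf I^{n,j}=\gr^jH^n_{\dR}(X).
\end{gathered}
\end{equation}
It also shows that $H^n(X,\Omega^{\ge j})\to H^{n-j}(X,\Omega^j)^{d=0}$ is surjective, which is the degeneration at $E_2$.

The \v Cech complex of a countable affinoid cover presents $H^q(X,\Omega^j)$ as the cokernel of a map of Fr\'echet spaces. By tameness this cokernel is quasi-separated. So the map has closed image, and the cokernel is Fr\'echet by (B4). The subobjects $\varprojlim\bD^{n,j}$ and $\varprojlim\mathbf Z^{n,j}$ are closed, since the quotients by them are quasi-separated.
\end{proof}

\section{Pro-\'etale cohomology of $\Bb_{\dR}$ and $\Bb_{\dR}^+$}\label{sdr}

This section translates the previous one by means of (B2). The spaces $\Fl^{\ad}$ and $U_m(Y)$ are quasi-compact, and $C$, $B_{\dR}^+$ and $B_{\dR}$ are flat over $K$. So tensoring with them commutes with forming the systems and spectral sequences attached to the complexes $\Omega^{\ge j}$ and $\Omega^j$. In particular
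\begin{equation}\label{bdr}
E_k(\Bb_{\dR})=E_k(\Omega^\bullet)\otimes_KB_{\dR},\qquad\bH^n(\Bb_{\dR})=\bH^n_{\dR}\otimes_KB_{\dR}.
\end{equation}
Inside the last system, put $\mathbf L^n=\bigoplus_j\mathbf I^{n,j}\otimes_Kt^{-j}B_{\dR}^+$.

\begin{prop}\label{bplus}
The map $\bH^n(\Bb_{\dR}^+)\to\bH^n(\Bb_{\dR})$ induces an exact sequence
\[
0\to\bigoplus_j\bD^{n,j}\otimes_KC(-j)\to\bH^n(\Bb_{\dR}^+)\to\mathbf L^n\to0 .
\]
This sequence maps to the sum over $j$ of the sequences \eqref{closed} tensored with $C(-j)$. The map is the identity on the left and reduction modulo $t$ on the right.
\end{prop}

\begin{proof}
By (B2), $\Bb_{\dR}^+$ is represented by the complex $\Fil^0(\Omega^\bullet\otimes B_{\dR})$, with terms $\Omega^i\otimes t^{-i}B_{\dR}^+$. One checks degree by degree that
\[
0\to\bigoplus_{j\ge1}\Omega^{\ge j}\otimes t^{1-j}B_{\dR}^+\xrightarrow{\ \delta\ }\bigoplus_{j\ge0}\Omega^{\ge j}\otimes t^{-j}B_{\dR}^+\to\Fil^0(\Omega^\bullet\otimes B_{\dR})\to0
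\]
is exact. Here $\delta$ is, on the $j$-th summand, the difference of the inclusions into the summands $j$ and $j-1$.

On $\bH^n$ the map $\delta$ is triangular with injective diagonal entries. So it is injective, and its cokernel is $\bH^n(\Bb_{\dR}^+)$. Apply the snake lemma to the sequences $0\to\bD^{n,j}\to\bH^n(\Omega^{\ge j})\to\Fil^j\to0$. On the $\Fil^j$, the map $\delta$ is injective with cokernel $\mathbf L^n$, by \eqref{split}. On the $\bD^{n,j}$, its off-diagonal entries vanish by Proposition \ref{key}(iii). As $\bD^{n,0}=0$, its cokernel there is $\bigoplus_j\bD^{n,j}\otimes C(-j)$.

For the last assertion, use the projection $\Fil^0(\Omega^\bullet\otimes B_{\dR})\to\bigoplus_j\Omega^j[-j]\otimes C(-j)$. Its restriction to $\Omega^{\ge j}\otimes t^{-j}B_{\dR}^+$ is the natural map onto the $j$-th summand.
\end{proof}

\section{Pro-\'etale cohomology of $\Bb_e$}\label{se}

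We now compute \eqref{ss} for $\Bb_\star$, where $\star\in\{e,\dR\}$, and compare the result with \eqref{bdr}.

Put $Q^s=H^s_{\et}(\Fl_C,\Qp)$. This group vanishes for odd $s$. The classes of Schubert varieties, which do not depend on the Borel subgroup, give $Q^{2j}=\bigoplus_{c(w)=j}\Qp(-j)$. Let $Y$ be closed and stable under a Borel subgroup. By purity, its algebraic \'etale local cohomology $Q^s_Y$ injects into $Q^s$, and the image is the span of the Schubert varieties contained in $Y$.

\begin{lemma}\label{cellular}
We have $H^s_{\pet}(\Fl_C^{\ad},\Bb_\star)=Q^s\otimes B_\star$. The map from $\bH^s_Y(\Bb_\star)$ to this group is injective, with image $Q^s_Y\otimes B_\star$.
\end{lemma}

\begin{proof}
We may enlarge $K$. Call a smooth $K$-variety $U$ \emph{good} if the natural map
\[
H^*_{\et}(U_C,\Qp)\otimes B_\star\to\bigl(H^*_{\pet}(U'_C,\Bb_\star)\bigr)_{U'}
\]
is an isomorphism of systems, where $U'$ runs through an exhaustion of $U^{\ad}$ by quasi-compact open sets. It suffices to prove that $\Fl\setminus Y$ is good for every $Y$, including $Y=\emptyset$.

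Both sides have Mayer--Vietoris sequences for Zariski open sets. So if three of $U_1$, $U_2$, $U_1\cap U_2$ and $U_1\cup U_2$ are good, then so is the fourth.

Both sides are also unchanged on passing to the total space of a vector bundle. To see this on the right, reduce by Mayer--Vietoris to $U\times\Aa^1$ with $U$ affine. The closed discs exhausting $\Aa^1$ can be interleaved with open discs, and (B3) applies.

By (B3), projective spaces are good. Hence $\Aa^c$ and $\Pp^c\setminus\{\mathrm{pt}\}$ are good, the latter being a line bundle over $\Pp^{c-1}$. So their intersection $\Aa^c\setminus\{0\}$ is good, and so is $\Aa^l\times(\Aa^c\setminus\{0\})$.

Now start from $Y=\Fl$ and remove one open cell $O_w$ at a time. By \eqref{chart}, the complement of $Y\setminus O_w$ is the union of $\Fl\setminus Y$ and $\mathscr U\cong\Aa^{l+c}$, and these meet in $\Aa^l\times(\Aa^c\setminus\{0\})$. So the complement stays good at each step.
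\end{proof}

Let $\mathbf E^{n,j}$ be the homology at $r=2j-n$ of the chain complex of finite systems
\[
\Bigl(\bigoplus_{c(w)=j}\Qp[J_m\backslash\cT_{w,r}](-j)\Bigr)_m,\qquad r\ge0 .
\]
Duality between chains and cochains gives
\begin{equation}\label{limE}
\varprojlim\mathbf E^{n,j}=\bigoplus_{c(w)=j}\widetilde H^{2j-n-1}(\cT_w)^*(-j).
\end{equation}

\begin{prop}\label{be}
The odd graded pieces of $W_\bullet$ on $\bH^n(\Bb_\star)$ vanish. There are $J(F)\times\GK$-equivariant identifications
\[
\gr^W_{2j}\bH^n(\Bb_\star)=\mathbf E^{n,j}\otimes_{\Qp}B_\star,\qquad\gr^W_{2j}\mathbf L^n=\mathbf E^{n,j}\otimes_{\Qp}B_{\dR}^+,
\]
compatible with the inclusions of $B_e$ and $B_{\dR}^+$ into $B_{\dR}$.
\end{prop}

\begin{proof}
By Lemmas \ref{cellular} and \ref{transfer}, forgetting supports embeds $E_1^{-r,s}(\Bb_\star)$ in the system $(\bigoplus_{\tau\in J_m\backslash\cT_r}Q^s\otimes B_\star)_m$, with image $(\bigoplus_\tau Q^s_{Y_\tau}\otimes B_\star)_m$. The differential $d_1$ is the simplicial boundary, and $J(F)$ acts trivially on $Q^s$. By \eqref{cells}, the odd rows vanish and $E_2^{n-2j,2j}(\Bb_\star)=\mathbf E^{n,j}\otimes B_\star$.

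For $\Bb_{\dR}$, the spectral sequence degenerates at $E_2$, by \eqref{bdr} and Proposition \ref{key}(i). The map $E_2(\Bb_e)\to E_2(\Bb_{\dR})$ is injective, so the same holds for $\Bb_e$.

It remains to identify the lattice. An open subgroup of $\GK$ acts trivially on $Q^{2j}(j)$. Taking its invariants in $Q^{2j}\otimes B_{\dR}=H^{2j}_{\dR}(\Fl)\otimes_KB_{\dR}$ gives
\[
Q^{2j}\otimes B_{\dR}^+=H^{2j}_{\dR}(\Fl)\otimes_Kt^{-j}B_{\dR}^+ .
\]
Sum this equality over $\tau$, and intersect it with $E_1^{-r,2j}(\Bb_{\dR})$. We obtain
\[
\Bigl(\bigoplus_\tau Q^{2j}_{Y_\tau}\otimes B_{\dR}^+\Bigr)_m=E_1^{-r,2j}(\Omega^\bullet)\otimes_Kt^{-j}B_{\dR}^+ .
\]
Now pass to $E_2$ and use \eqref{split}.
\end{proof}

\section{Proof of the main theorem}\label{sproof}

It remains to combine the three period sheaves.

\begin{proof}[Proof of Theorem \ref{main}]
By (B1), there is a long exact sequence of systems
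\[
\cdots\to\bH^n(\Qp)\to\bH^n(\Bb_e)\oplus\bH^n(\Bb_{\dR}^+)\to\bH^n(\Bb_{\dR})\to\cdots .
\]
Consider the filtered map $\bH^n(\Bb_e)\oplus\mathbf L^n\to\bH^n(\Bb_{\dR})$. By Proposition \ref{be}, on $\gr^W_{2j}$ it is the tensor product of $\mathbf E^{n,j}$ with the surjection $B_e\oplus B_{\dR}^+\to B_{\dR}$, whose kernel is $\Qp$. So the map is surjective, and its kernel $\mathbf V^n$ is a finite system with graded pieces $\mathbf E^{n,j}$. The long exact sequence therefore breaks up, and Proposition \ref{bplus} gives
\begin{equation}\label{promain}
0\to\bigoplus_j\bD^{n,j}\otimes_KC(-j)\to\bH^n(\Qp)\to\mathbf V^n\to0 .
\end{equation}
The map $\mathbf V^n\otimes B_{\dR}^+\to\mathbf L^n$ is an isomorphism on graded pieces. Reducing it modulo $t$, we get a filtered isomorphism
\begin{equation}\label{HT}
\mathbf V^n\otimes_{\Qp}C\cong\bigoplus_j\mathbf I^{n,j}\otimes_KC(-j).
\end{equation}

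Put $V^n=\varprojlim\mathbf V^n$. By tameness, $R^1\varprojlim$ vanishes on all terms of \eqref{promain}, and $\varprojlim$ commutes with the tensor products by $C$. Thus \eqref{milnor} and \eqref{limits} give the exact sequence of the theorem, as a sequence of solid vector spaces.

By Proposition \ref{bplus}, this sequence maps to the limit of the sum of the sequences \eqref{closed} tensored with $C(-j)$. The map is the identity on the left, and on the right it is given by \eqref{HT}. This proves (iii). It also exhibits $H^n_{\pet}(X_C,\Qp)$ as a fibre product of spaces that are Fr\'echet, by Theorem \ref{hodge}. So this group is Fr\'echet, and the sequence is strict by the open mapping theorem. All the maps used are equivariant.

The graded pieces in (i) are given by \eqref{limE}. To split the filtration, write $\mathbf V^n$ as a system of finite-dimensional spaces, and let $S^n$ be the direct limit of their duals. Then $V^n=(S^n)^*$. By \eqref{HT}, the dual filtration on $S^n\otimes_{\Qp}C$ splits $J(F)$-equivariantly. Composing the sections with a $\Qp$-linear retraction $C\to\Qp$ splits the filtration on $S^n$. This proves (i).

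Finally, let $b$ be basic. By Proposition \ref{steinberg}, the $j$-th graded piece of $S^n$ is the sum of the $v_{I_w}(j)$ with $c(w)=j$ and $|\Delta\setminus I_w|=2j-n$. Different graded pieces thus have no common constituent. So the $J(F)$-equivariant splitting is unique, and hence it is $\GK$-equivariant. This proves (ii).
\end{proof}

\appendix

\section{Functional analysis of inverse systems}\label{app}

We collect the properties of systems that were used to pass to the limit.

\subsection{Finite and tame systems}
A system is \emph{finite} if it is isomorphic to a system of finite-dimensional spaces. Equivalently, for each $m$, some transition map into the $m$-th term factors through a finite-dimensional space. Finite systems are stable under kernels and cokernels. They are also stable under extensions: in a levelwise extension, push out along such a factorization for the subobject, and pull back along one for the quotient.

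A system $\mathbf M$ over $K$ is \emph{tame} if $R^1\varprojlim\mathbf M=0$, the limit $\varprojlim\mathbf M$ is quasi-separated, and $(R\varprojlim\mathbf M)\otimes_KC\to R\varprojlim(\mathbf M\otimes_KC)$ is an isomorphism. A condensed group is quasi-separated exactly when $0$ is closed in it, and this passes to extensions. So tame systems are stable under extensions and direct summands. By (B4), a system of Banach spaces is tame if the closures of the images in each term stabilize. In particular, finite systems are tame.

\subsection{Completed highest weight modules}\label{shw}
For a Lie lattice $\fg^\circ\subset\fg$ and $k\ge0$, let $A_k$ be obtained from $U(p^k\fg^\circ)$ by completing $p$-adically and inverting $p$. The ring $U(p^k\fg^\circ)$ is noetherian and $p$ is central in it. So $A_k$ is a noetherian Banach algebra, flat over its dense subalgebra $U(\fg)$. Finitely generated $A_k$-modules are canonically Banach spaces, their submodules are closed, and maps between them are strict \cite[Proposition 2.1]{ST}.

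Assume now that $G_K$ is split, with split reductive model $\mathcal G$ over $\cO_K$, and take $\fg^\circ=\operatorname{Lie}\mathcal G$. We consider only pairs $(B,T)$ that are $\mathcal G(\cO_K)$-conjugate to the standard one. Every Borel subgroup occurs in such a pair, by the Iwasawa decomposition. Highest weight modules are taken with respect to any such pair, with highest weight in $X^*(T)$. The next lemma is of a well-known kind; compare \cite{Sch}.

\begin{lemma}\label{simple}
Let $L$ be a simple highest weight module. Then $\widehat L=A_k\otimes_{U(\fg)}L$ is a simple $A_k$-module containing $L$. If $L$ is non-trivial, then $\widehat L^{\fg}=0$ and $\fg\widehat L=\widehat L$.
\end{lemma}

\begin{proof}
Let $h$ be the derivative of a regular dominant cocharacter of $T$. Its eigenspaces $L_a$, for $a\in\Zz$, are finite-dimensional. The $U(p^k\fg^\circ)$-module generated by a highest weight vector is a direct sum of finitely generated lattices in the $L_a$. So $\widehat L$ is the completed direct sum of the $L_a$.

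Suppose that a submodule contains $z=\sum z_a\ne0$. It is closed, and polynomials are dense in the continuous functions $\phi$ on $\Zz_p$. So it contains every $\sum\phi(a)z_a$. Taking characteristic functions of shrinking neighbourhoods of $a$, we see that it contains each $z_a$. It therefore contains $L$, and equals $\widehat L$.

An invariant vector spans a submodule, so $\widehat L^{\fg}=0$ if $L$ is non-trivial. The right ideal $\fg A_k$ is closed. It is thus the closure of the augmentation ideal of $U(\fg)$, and is two-sided. So $\fg\widehat L$ is a submodule, and it is non-zero if $L$ is non-trivial.
\end{proof}

Let $\cN_k$ be the category of $A_k$-modules of finite length whose constituents have the form $\widehat L$ with $L$ non-trivial. The pair $(B,T)$ may vary with the constituent. This category is stable under subquotients, extensions, and twisting by $\mathcal G(\cO_K)$. For $k'\le k$, the functor $A_{k'}\otimes_{A_k}-$ is right exact, so it sends $\cN_k$ into $\cN_{k'}$.

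\begin{df}
A system of solid $\fg$-modules is \emph{of type $\cN$} if it is isomorphic to a system $(M_i)$ with $M_i\in\cN_{k_i}$, where $(k_i)$ is non-decreasing and unbounded.
\end{df}

Equivalently, for all $m$ and $k_0$, some transition map into the $m$-th term factors $\fg$-linearly through an object of $\cN_k$ with $k\ge k_0$. Indeed, a chain of such factorizations produces the system $(M_i)$.

\begin{prop}\label{typeN}\leavevmode
\begin{enumerate}[(i)]
\item Systems of type $\cN$ are stable under finite direct sums, and under kernels and cokernels of $\fg$-linear morphisms between them.
\item There is no non-zero $\fg$-linear morphism, in either direction, between a system of type $\cN$ and a system on which $\fg$ acts trivially.
\item Systems of type $\cN$ are tame, also when viewed over a subfield of $K$ containing $\Qp$.
\end{enumerate}
\end{prop}

\begin{proof}
By density, a continuous $\fg$-linear map from an object of $\cN_k$ to an object of $\cN_{k'}$, with $k\ge k'$, is $A_k$-linear.

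(i) First we show that the $k_i$ can be lowered. Let $k'_i\le k_i$ be non-decreasing and unbounded. Then $(M_i)\to(A_{k'_i}\otimes_{A_{k_i}}M_i)$ is an isomorphism of systems. Indeed, once $k'_l\ge k_i$, the transition map $M_l\to M_i$ extends to $A_{k'_l}\otimes_{A_{k_l}}M_l$, and these extensions define an inverse.

So two systems of type $\cN$ can be presented with the same sequence $(k_i)$, which settles direct sums. Given a morphism, reindex its source so that the morphism is levelwise and the source has the larger $k_i$. Then lower these to those of the target. The morphism is now levelwise in $\cN_{k_i}$. Its kernel and cokernel lie in $\cN_{k_i}$, and by strictness they agree with the solid ones.

(ii) By Lemma \ref{simple}, the maps $M_i\to\fg^*\otimes M_i$ are injective and the maps $\fg\otimes M_i\to M_i$ are surjective. By (B4), this remains true for the associated solid spaces.

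(iii) The closure of the image of $M_l\to M_i$ is an $A_{k_i}$-submodule. These submodules decrease with $l$, and they stabilize because $M_i$ has finite length.
\end{proof}

\end{document}
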